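\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\nb}{\mathbf n}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Twist grain boundary phase]{The smectic order parameter near the
upper critical chirality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Landau-de Gennes theory of chiral liquid crystals, smectic
layers are described by a complex order parameter. Renn and Lubensky
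predicted in 1988 that the layers first appear in the bulk as a twist
grain boundary phase: a stack of equal slabs, each rotated by a fixed
angle with respect to the previous one. We prove this for energy
minimizers near the transition, in the limit of long pitch and large
elastic constants. No periodicity is assumed. The energy, the density,
the thickness of the slabs and the angle between them are determined
explicitly to leading order.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the ground states of the Landau-de Gennes
functional of a chiral smectic A liquid crystal. The sample is
$\Omega_L=L\Omega$, where $\Omega\subset\R^3$ is a fixed bounded domain
with smooth boundary and $L>0$. With the unit of length chosen so that
the chirality equals $1$, the functional reads
\begin{multline}\label{eq:LdG}
\mathcal E(\psi,\nb)=\int_{\Omega_L}\Big(|(\nabla-iq\nb)\psi|^2
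-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\\
+K_1(\Div\nb)^2+K_2(\nb\cdot\curl\nb+1)^2
+K_3|\nb\times\curl\nb|^2\Big)\,dx\,.
\end{multline}
The order parameter $\psi\in H^1(\Omega_L;\mathbb C)$ gives the
amplitude and the position of the layers. The director $\nb$ is a unit
vector field whose divergence and curl are in $L^2$. The number $q$ is
the wave number of the layers, $\kappa$ is fixed by the temperature,
and $K_1,K_2,K_3>0$ are the elastic constants. The saddle-splay term is
omitted. Minimizers exist by the direct method, and we write
$\mathrm E_{\rm gs}$ for the minimum of $\mathcal E$.

The elastic part of \eqref{eq:LdG} vanishes on the \emph{helices}
\[
Q\,\nb_0(Q^Tx)\,,\qquad Q\in SO(3)\,,\qquad
\nb_0(x)=(\cos x_3,\sin x_3,0)\,.
\]
Let $\mu=\mu(q)$ be the bottom of the spectrum of
$\cL=-(\nabla-iq\nb_0)^2$ in $L^2(\R^3)$, and let
\[
t=\kappa^2-\mu(q)\,.
\]
De Gennes \cite{dG} observed that smectics behave like superconductors,
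with twist in the role of the magnetic field. The condition $t=0$
defines the upper critical chirality, which corresponds to the second
critical field. For large elastic constants, the physical picture is
the following.
\begin{itemize}
\item When $t<0$, the bulk is cholesteric: $\nb$ is a helix, and layers
can only form near the boundary.
\item When $t$ is small and positive, the bulk splits into equal
smectic slabs stacked along the axis of the helix. Consecutive slabs
are rotated by a fixed angle, and they meet along a wall of equally
spaced screw dislocations.
\end{itemize}
The second state is the \emph{twist grain boundary} phase. It was
predicted by Renn and Lubensky \cite{RL}, who computed the energy of
such stacks, and it was observed soon afterwards \cite{Go}.

The mathematical analysis of \eqref{eq:LdG} has followed the analogy
with superconductivity. The papers \cite{BCLP,Pan} estimate the values
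of the parameters at which $\psi$ ceases to vanish. The limit of large
elastic constants and the layers localized at the boundary are studied
in \cite{Al08,HP,FKP}. To our knowledge, it has remained open whether
minimizers form the twist grain boundary phase, and the leading term of
their energy at the bulk transition has not been identified.

For superconductors, more is known. Near the second critical field the
order parameter is close to the lowest Landau level, and its energy is
governed by Abrikosov's quartic functional \cite{Al06,AS,FK}. Kachmar
\cite{K} used this approximation in small squares to obtain the local
density of the order parameter. The constant in these formulas was
recently identified with the value $1.1596\ldots$ of the triangular
lattice \cite{DS}, following the proof of the universal optimality of
that lattice \cite{OA}. We do not use these two recent results. Indeed,
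the smectic selects a different pattern and a different constant.

To describe them, let
\begin{equation}\label{eq:B}
B(\alpha)=\frac{\alpha}{\sqrt{2\pi}}
\Big(1+4\sum_{n\geq1}e^{-n^2\alpha^2/2}\Big)\,,\qquad(\alpha>0)\,.
\end{equation}
We shall see that $B$ has a unique minimum point $a$, and we put
$\beta=B(a)$. Numerically, $a\approx2.447$ and $\beta\approx1.1718$.
Let $\cM$ be the set of functions
\begin{equation}\label{eq:M}
W(X,Y,Z)=\Big(\frac{a}{\beta\sqrt\pi}\Big)^{1/2}\sum_{j\in\Z}
e^{i\alpha_j}\,e^{is_jY-is_j^2X/2}\,e^{-(Z-s_j)^2/2}\,,\qquad
s_j=s_0+ja\,,
\end{equation}
where $s_0$ and the phases $\alpha_j$ are arbitrary real numbers. This
set is compact for locally uniform convergence. Given a function $u$
(extended by zero), a point $p$ and a rotation $Q$, define the blow-up
\[
u_{p,Q}(X,Y,Z)=e^{-i(q-\frac14)X}\,
u\Big(p+Q\big(X,\tfrac{Y}{\sqrt q},\tfrac{Z}{\sqrt q}\big)\Big)\,,
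\]
and its distance to $\cM$,
\[
d_R(u;p)=\min_{Q\in SO(3)}\ \min_{W\in\cM}
\|u_{p,Q}-W\|_{L^2((-R,R)^3)}\,.
\]

Our main result is the following.

\begin{thm}\label{thm:main}
There is a function $K_0(q,t)$ with the following property. Suppose
that $t$, $L$ and the elastic constants depend on $q$ and satisfy
\[
0<t\ll1\,,\qquad L\gg q^2t^{-3}\,,\qquad
\min(K_1,K_2,K_3)\geq K_0(q,t)\,,\qquad(q\to\infty)\,.
\]
Let $(\psi,\nb)$ be a minimizer of \eqref{eq:LdG}. Then, as
$q\to\infty$:
\begin{enumerate}
\item The ground state energy is
\[
\mathrm E_{\rm gs}=-\frac{t^2}{2\beta\kappa^2}\,|\Omega_L|\,
\big(1+o(1)\big)\,.
\]
\item For every smooth domain $D\subset\Omega$,
\[
\frac1{|LD|}\int_{LD}|\psi|^2\,dx=\frac{t}{\beta\kappa^2}\,
\big(1+o(1)\big)\,.
\]
\item For all $R>0$ and $\delta>0$,
\[
\big|\big\{p\in\Omega_L~:~d_R\big(\kappa t^{-1/2}\psi;p\big)>\delta
\big\}\big|=o(|\Omega_L|)\,.
\]
\end{enumerate}
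\end{thm}

The third assertion is the twist grain boundary structure. The $j$-th
term of \eqref{eq:M} is a slab of flat layers centered on the plane
$Z=s_j$. In the original variables, all slabs have thickness
$a/\sqrt q$ and the same amplitude, and the layer normal turns by the
angle $a/\sqrt q$ from one slab to the next.

The dislocations can also be read off \eqref{eq:M}. On the plane
$Z=s_j$ the $j$-th term dominates the sum of the others, because
$2\sum_{n\geq1}e^{-n^2a^2/2}\approx0.1$. For fixed $X$, the function
$e^{Z^2/2}W$ is holomorphic in $Y-iZ$. By the argument principle, each
strip $s_j<Z<s_{j+1}$ therefore contains one row of simple zeros, with
spacing $2\pi/a$. The ratio of the slab thickness to the distance
between dislocations is $a^2/2\pi\approx0.953$.

The proof follows the scheme of \cite{K}. We cut the minimizer into
cells, approximate it in each cell by a ground state of the linear
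operator, and obtain its $L^2$-norm from the quartic energy. The new
point is the quartic problem itself. The ground states of $\cL$ have
wave vectors on a circle, which becomes a parabola after blow-up. A
parabola contains no arithmetic progression, so the resonances that
favor Abrikosov's lattice are absent. This reduces the problem to one
for masses on a line, which we solve exactly (Theorem~\ref{thm:limit}).

Three known ideas enter this step. We describe local limits by
stationary random fields, as Sandier and Serfaty do in \cite{SS}. The
orthogonality in Lemma~\ref{lem:parabola} is a version of the classical
$L^4$ argument for plane curves \cite{Fe}. The auxiliary function of
Lemma~\ref{lem:f} is the one-dimensional function of Cohn and Kumar
\cite{CK}; see also \cite{CLV} for Laplace transform representations of
this kind. The trial states for the upper bound are those of \cite{RL}.

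Theorem~\ref{thm:main} has some limitations. The bound $K_0$ does not
depend on the sample, but it comes from compactness and is not
explicit. Moderate elastic constants are not covered. The phases
$\alpha_j$ are not determined, and the condition on $L$ is not
optimized. For $1\ll t\ll q$ we expect the triangular constant to
replace $\beta$, but we do not study that regime.

Throughout, $A\ll A'$ means that $A/A'\to0$ as $q\to\infty$. The letter
$C$ denotes constants independent of $q,t,L$ and the $K_j$. The ball of
center $y$ and radius $\ell$ is $B_\ell(y)$, and $B_\ell=B_\ell(0)$. We
write $x'=(x_1,x_2)$, $\Delta'=\partial_1^2+\partial_2^2$ and
$r_0=q-\frac14$.

\section{Preliminary estimates}

With $\psi=\sqrt t\,\kappa^{-1}u$, the first line of \eqref{eq:LdG}
equals $t^2\kappa^{-2}\cF(u,\nb)$, where
\begin{equation}\label{eq:F}
\cF(u,\nb)=\int\Big(\frac1t\big(|(\nabla-iq\nb)u|^2-\mu|u|^2\big)
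-|u|^2+\frac12|u|^4\Big)\,dx\,.
\end{equation}
The integrand is at least $-\kappa^4/(2t^2)$.

Take the Fourier transform in $x'$, with dual variable
$k=r(\cos\theta,\sin\theta)$. Then $\cL$ becomes the family of Mathieu
operators
\begin{equation}\label{eq:fiber}
-\partial_3^2+|k-q\nb_0|^2
=-\partial_3^2+(r-q)^2+2qr\big(1-\cos(x_3-\theta)\big)\,.
\end{equation}
The bottom of the spectrum of $-\partial_z^2+2w(1-\cos z)$ in $L^2(\R)$
is its lowest $2\pi$-periodic eigenvalue $\lambda(w)\geq0$. By
\cite[28.8.1]{DLMF},
\begin{equation}\label{eq:mathieu}
\lambda(w)=\sqrt w-\tfrac1{16}+O(w^{-1/2})\,,\qquad(w\to\infty)\,.
\end{equation}
Thus $\mu=\min_{r\geq0}e(r)$, where $e(r)=(r-q)^2+\lambda(qr)$.

\begin{lem}\label{lem:band}
For large $q$ we have $\mu=q-\frac18+O(q^{-1})$, and
\[
e(r)-\mu\geq\tfrac12(r-r_0)^2-Cq^{-1}\,,\qquad(r\geq0)\,.
\]
\end{lem}

\begin{proof}
If $|r-q|\leq q/2$, then \eqref{eq:mathieu} and the expansion of
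$\sqrt{qr}$ give
\[
e(r)=q-\tfrac18+(r-r_0)^2+O\big(q^{-1}(1+(r-r_0)^2)\big)\,.
\]
If $|r-q|\geq q/2$, then $e(r)\geq(r-q)^2\geq q+\frac12(r-r_0)^2$. Both
claims follow.
\end{proof}

The next lemma shows that a function of negative energy is close to a
ground state of $\cL$. We introduce
\[
\nu=(-\sin x_3,\cos x_3,0)\,,\qquad D_1=\nb_0\cdot\nabla-iq\,,\qquad
D_2=\nu\cdot\nabla\,,
\]
so that $|(\nabla-iq\nb_0)v|^2=|D_1v|^2+|D_2v|^2+|\partial_3v|^2$. When
a radius $\ell$ is given, we write
$\av h=|B_\ell|^{-1}\int_{\R^3}h\,dx$.

\begin{lem}\label{lem:apriori}
Let $q$ be large and $0<t\leq1$. Let $v\in H^1_0(B_\ell)$ satisfy
$\cF(v,\nb_0)\leq0$. Then $\av{|v|^2}\leq2$, $\av{|v|^4}\leq4$ and
\begin{equation}\label{eq:ap1}
\av{|D_1v|^2}+\av{|(\partial_3+iD_2)v|^2}
+q^{-1}\av{|D_2v|^2+|\partial_3v|^2}\leq C\,.
\end{equation}
Moreover, $v=v_1+v_2$ with
\begin{equation}\label{eq:ap2}
r_0^{-2}\av{|(\Delta'+r_0^2)v_1|^2}+\av{|v_2|^2}\leq C(t+q^{-1})\,.
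\end{equation}
\end{lem}

\begin{proof}
Since $\cL\geq\mu$, we have
$\frac12\av{|v|^4}\leq\av{|v|^2}\leq\av{|v|^4}^{1/2}$. This gives the
first two bounds, and then
\begin{equation}\label{eq:excess}
\av{|(\nabla-iq\nb_0)v|^2}-\mu\av{|v|^2}\leq2t\,.
\end{equation}
In particular, the last term of \eqref{eq:ap1} is bounded. On the
Fourier side, $iD_2$ is multiplication by $-k\cdot\nu$, whose
derivative in $x_3$ is $k\cdot\nb_0$. An integration by parts gives
\[
\av{|(\nabla-iq\nb_0)v|^2}=\av{|(\partial_3+iD_2)v|^2}
+\av{|(D_1+\tfrac i2)v|^2}+\big(q-\tfrac14\big)\av{|v|^2}\,.
\]
As $\mu\leq q$, this identity and \eqref{eq:excess} prove
\eqref{eq:ap1}.

By Lemma~\ref{lem:band} and \eqref{eq:excess}, we have
$\av{|(\sqrt{-\Delta'}-r_0)v|^2}\leq C(t+q^{-1})$. Let $v_1$ be the
part of $v$ with frequencies $\big||k|-r_0\big|\leq1$. Then
\eqref{eq:ap2} follows from Plancherel's theorem.
\end{proof}

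We use the following result of \cite{BCLP}: a unit vector field of
class $H^1$ in a ball that satisfies $\Div\nb=0$ and $\curl\nb+\nb=0$
is a helix. Note that the family of helices is invariant under
translations. Let
\[
N(\nb)=(\Div\nb)^2+|\curl\nb+\nb|^2\,.
\]
The elastic energy density in \eqref{eq:LdG} is at least
$\min(K_1,K_2,K_3)\,N(\nb)$.

\begin{lem}\label{lem:freeze}
Let $q,t>0$ and $\ell=1/t$. There is $\Lambda=\Lambda(q,t)>0$ with the
following property. Let $\nb$ be a director field in $B_{2\ell}$, let
$v\in H^1_0(B_\ell)$, and suppose that
\[
\frac{\cF(v,\nb)}{|B_\ell|}
+\frac{\Lambda}{|B_{2\ell}|}\int_{B_{2\ell}}N(\nb)\,dx\leq0\,.
\]
Then $\cF(v,\mathbf h)\leq\cF(v,\nb)+t|B_\ell|$ for some helix
$\mathbf h$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $(v_j,\nb_j)$ with
$\Lambda_j\to\infty$. As $\cF$ is bounded below, $N(\nb_j)\to0$ in
$L^1(B_{2\ell})$. By the interior estimate for the div-curl system,
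$\nb_j$ is bounded in $H^1(B_\ell)$. A subsequence converges in
$L^4(B_\ell)$ to a unit field $\mathbf h\in H^1(B_\ell)$ with
$N(\mathbf h)=0$, which is a helix. Since $\cF(v_j,\nb_j)\leq0$, the
sequence $v_j$ is bounded in $H^1$ and in $L^4$. Hence
\[
|\cF(v_j,\mathbf h)-\cF(v_j,\nb_j)|\leq
C(q,t)\,\|\nb_j-\mathbf h\|_{L^4(B_\ell)}\to0\,,
\]
which is a contradiction.
\end{proof}

\section{The limiting problem}

\subsection{Stationary fields with spectrum on a parabola}

Let $V(X,Y)$ be a continuous complex random field on $\R^2$. Assume
that its law is invariant under translations and under multiplication
by constant phases, and that it is ergodic for the joint action of
these two groups. We identify a stationary field with its value at the
origin.

Translations act unitarily on the square integrable random variables,
so each such variable has a spectral measure on $\R^2$. We call the
support of this measure its spectrum. It is the smallest closed set
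that almost surely contains the support of the Fourier transform of the
sample function. Consequently, if two fields have finite fourth moments
and one of them has compact spectrum, then the spectrum of their
product lies in the sum of their spectra.

If $h_1,h_2$ are square integrable and invariant under constant phases,
their components at frequency $0$ are their expectations, by
ergodicity. Therefore
\begin{equation}\label{eq:indep}
\Ex[h_1\overline{h_2}]=\Ex[h_1]\,\overline{\Ex[h_2]}
\quad\text{when the spectra of $h_1$ and $h_2$ meet at most at $0$.}
\end{equation}

\begin{lem}\label{lem:parabola}
Suppose that $\Ex|V|^4<\infty$ and that the spectral measure of $V$ is
the image of a measure $\sigma$ on $\R$ under
$\Gamma(s)=(-s^2/2,s)$. Then
\[
\Ex|V|^4\geq2\sigma(\R)^2-\sum_{s\in\R}\sigma(\{s\})^2\,.
\]
\end{lem}

\begin{proof}
The chord $\Gamma(s)-\Gamma(s')=(s-s')\big(-\frac{s+s'}2,1\big)$
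determines $(s,s')$ unless it is zero. So if two rectangles
$I\times J$ and $I'\times J'$ are disjoint, the sets
$\Gamma(I)-\Gamma(J)$ and $\Gamma(I')-\Gamma(J')$ meet at most at $0$.

Let $J_1,\dots,J_n$ be disjoint compact intervals, and let $\chi_j$ be
smooth functions supported in $J_j$ with $0\leq\chi_j\leq1$. Put
$V_j=\chi_j(-i\partial_Y)V$. This is the convolution of $V$ with a
Schwartz function of $Y$, so $\Ex|V_j|^4<\infty$. The spectrum of
$V_i\overline{V_j}$ lies in $\Gamma(J_i)-\Gamma(J_j)$, and that of
$V\overline{V_j}$ lies in the closed set $\Gamma(\R)-\Gamma(J_j)$.

By \eqref{eq:indep}, the constant $1$ and the variables
$V_i\overline{V_j}$ with $i\neq j$ are pairwise orthogonal. For
$i\neq j$, \eqref{eq:indep} also gives
\begin{align*}
\Ex\big[|V_i|^2|V_j|^2\big]&=\int\chi_i^2\,d\sigma\int\chi_j^2\,d\sigma\,,\\
\Ex\big[|V|^2\,\overline{V_i}V_j\big]
&=\Ex\Big[(V\overline{V_i})\,\overline{(V\overline{V_j})}\Big]
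=\int\chi_i\,d\sigma\int\chi_j\,d\sigma\,.
\end{align*}
Apply Bessel's inequality to $|V|^2$ and use $\chi_j^2\leq\chi_j$. The
result is
\[
\Ex|V|^4\geq\sigma(\R)^2
+\sum_{i\neq j}\int\chi_i\,d\sigma\int\chi_j\,d\sigma\,.
\]
Let the $\chi_j$ increase to the indicator functions of the open cells
of a finite partition of $[-A,A]$ whose endpoints are not atoms of
$\sigma$. Then let the mesh tend to $0$ and $A$ to $\infty$. The sum
tends to
$(\sigma\otimes\sigma)\{s\neq s'\}=\sigma(\R)^2-\sum_s\sigma(\{s\})^2$.
\end{proof}

\subsection{Masses on the line}

Let $G(x)=e^{-x^2/2}$, and write $\hat f(\xi)=\int f(x)e^{-i\xi x}dx$.
The number $a$ constructed in the next lemma will turn out to be the
minimum point of \eqref{eq:B}.

\begin{lem}\label{lem:f}
There are a number $a>0$ and an even continuous function $f$, with
$|f(x)|\leq C(1+x^2)^{-1}$, such that:
\begin{enumerate}
\item $f(0)=1$, $f=2G$ on $a\Z\setminus\{0\}$, and $f<2G$ on
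$\R\setminus a\Z$;
\item $\hat f(\xi)>0$ for $|\xi|<2\pi/a$, and $\hat f(\xi)=0$
otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b_{2n-1}=b_{2n}=n^2a^2$ for $n\geq1$. Let $\zeta_j$ be independent
exponential variables with means $1/b_j$, and define
\[
T_k=\sum_{j>k}\zeta_j\,,\qquad
P_k(y)=\prod_{j>k}\Big(1-\frac y{b_j}\Big)\,,\qquad(k\geq0)\,.
\]
The variable $T_0$ is positive and finite, it has no atoms, and it
scales like $a^{-2}$. We choose $a$ so that
$\mathbb P(T_0>\frac12)=\frac12$.

Since $T_k\downarrow0$, the events
$A_k=\{T_k\leq\frac12<T_{k-1}\}$, $k\geq1$, partition
$\{T_0>\frac12\}$ up to a null set. Let $p_k=\mathbb P(A_k)$. By the
lack of memory of $\zeta_k$, the law of $T_0-\frac12$ given $A_k$ is
that of $\zeta_1+\dots+\zeta_k$. For $y<a^2$ we have
$\Ex\,e^{yT_0}=1/P_0(y)$. Splitting this expectation gives
\begin{equation}\label{eq:split}
e^{-y/2}=P_0(y)\,\Ex\big[e^{y(T_0-1/2)};\,T_0\leq\tfrac12\big]
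+\sum_{k\geq1}p_kP_k(y)\,.
\end{equation}
All terms are entire in $y$, because
$|P_k(y)|\leq\exp(|y|\sum_j1/b_j)$. So \eqref{eq:split} holds for all
$y$.

Define $f(x)=2\sum_kp_kP_k(x^2)$. Then $f(0)=1$. For $y\geq0$ the
expectation in \eqref{eq:split} lies in $(0,1]$, and
$P_0(x^2)=\sin^2(\pi x/a)/(\pi x/a)^2$. This proves (1) and the decay
of $f$.

For (2), we use Cauchy's integral \cite[5.12.5]{DLMF} and the product
formula for the Gamma function. They show that, for $N\geq0$, the
product $\prod_{n>N}\big(1-x^2/(n^2a^2)\big)$ is the characteristic
function of the probability density proportional to
$\cos^{2N}(a\xi/2)$ on $(-\pi/a,\pi/a)$. Each $P_k(x^2)$ is a product
of two such functions. It is therefore the characteristic function of a
continuous density that is positive for $|\xi|<2\pi/a$ and zero
elsewhere. As $p_k\geq0$, $\sum p_k=\frac12$ and $\hat f$ is
continuous, (2) follows.
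\end{proof}

Let $m$ be a stationary nonnegative random measure on $\R$ with
$\Ex\,m([0,1])^2<\infty$. Its intensity is $\rho=\Ex\,m([0,1))$. Its
reduced second moment measure $\gamma$ is defined by
\[
\Ex\iint h(s,s')\,dm(s)\,dm(s')=\iint h(s,s+x)\,ds\,d\gamma(x)\,,
\qquad(h\geq0)\,.
\]
We recall two facts from \cite[Chapter~8]{DV}. The measure $\gamma$ is
uniformly bounded on unit intervals. There is a tempered measure
$\hat\gamma\geq\rho^2\delta_0$ such that
$\int h\,d\gamma=\int\hat h\,d\hat\gamma$ for all Schwartz functions
$h$.

This identity extends to the function $f$ of Lemma~\ref{lem:f}. To see
it, apply the identity to $f(x)g(\varepsilon x)$, where $g(0)=1$ and
$\hat g\in C_c^\infty$, and let $\varepsilon\to0$.

\begin{prop}\label{prop:line}
Let $a$ be as in Lemma~\ref{lem:f}, and suppose that $\rho>0$. Then
\begin{equation}\label{eq:line}
2\int G\,d\gamma-\gamma(\{0\})\geq\sqrt{2\pi}\,B(a)\,\rho^2\,.
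\end{equation}
If equality holds, then almost surely
$m=a\rho\sum_{j\in\Z}\delta_{s_0+ja}$ for some random $s_0$. Moreover,
$a$ is the unique minimum point of $B$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:f},
\[
2\int G\,d\gamma-\gamma(\{0\})\geq\int f\,d\gamma
=\int\hat f\,d\hat\gamma\geq\hat f(0)\rho^2\,.
\]
Poisson summation gives $\hat f(0)=a\sum_nf(na)=\sqrt{2\pi}\,B(a)$.
This proves \eqref{eq:line}.

Suppose that equality holds. The first inequality above shows that
$\gamma$ is carried by $a\Z$. So $m$ is almost surely carried by one
coset of $a\Z$, and $\hat\gamma$ has period $2\pi/a$. The second
inequality shows that $\hat\gamma=\rho^2\delta_0$ on
$(-2\pi/a,2\pi/a)$. Hence $\hat\gamma=\rho^2\sum_n\delta_{2\pi n/a}$,
that is, $\gamma=a\rho^2\sum_n\delta_{na}$.

Each interval $I=[ja,(j+1)a)$ contains one point of the coset. Therefore
\[
\Ex\,m(I)^2=a\gamma(\{0\})=(a\rho)^2=\big(\Ex\,m(I)\big)^2\,,
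\]
and $m(I)=a\rho$ almost surely.

Finally, take $m=\alpha\sum_j\delta_{s_0+j\alpha}$ with $s_0$ uniform
in $[0,\alpha)$. Then $\rho=1$, and the left side of \eqref{eq:line} is
$\sqrt{2\pi}\,B(\alpha)$. So $B(\alpha)\geq B(a)$, with equality only
for $\alpha=a$.
\end{proof}

\subsection{The Renn-Lubensky energy}

Let $\mathcal S$ be the closed subspace of $L^2_{\rm loc}(\R^3)$ formed
by the distributional solutions of
\begin{equation}\label{eq:system}
(\partial_Z+i\partial_Y+Z)U=0\,,\qquad
\big(i\partial_X+\tfrac12\partial_Y^2\big)U=0\,.
\end{equation}
The first equation says that $e^{Z^2/2}U$ is holomorphic in $Y-iZ$. It
controls all derivatives in $Y$ and $Z$, and the second equation then
controls the derivatives in $X$. So the elements of $\mathcal S$ are
smooth, and their derivatives on a compact set are bounded by their
$L^2$-norm on a neighborhood of it.

The space $\mathcal S$ is invariant under translations in $(X,Y)$,
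under constant phases, and under the \emph{boosts}
\begin{equation}\label{eq:boost}
U\longmapsto e^{-i(Z_0Y+Z_0^2X/2)}\,U(X,Y+Z_0X,Z+Z_0)\,,
\qquad(Z_0\in\R)\,.
\end{equation}
A random element of $\mathcal S$ is called \emph{stationary} if its law
is invariant under all these maps. The law of $|U(X,Y,Z)|$ is then the
same at all points, and we write $\Ex|U|^2$ and $\Ex|U|^4$ for its
moments.

\begin{thm}\label{thm:limit}
Let $U$ be a stationary random element of $\mathcal S$ with
$\Ex|U|^4<\infty$. Then
\[
\Ex|U|^4\geq\beta\,\big(\Ex|U|^2\big)^2\,.
\]
If equality holds and $\Ex|U|^2=1/\beta$, then $U\in\cM$ almost surely.
\end{thm}

\begin{proof}
Let $\mathcal I$ be the $\sigma$-field of events that are invariant
under translations in $(X,Y)$ and under constant phases. Conditioning
on $\mathcal I$ decomposes the law of $U$ into ergodic laws. Under
almost every one of them, the supremum of each derivative of $U$ on
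each compact set has a finite fourth moment.

Fix such a law, and put $V_Z=U(\cdot,\cdot,Z)$ and $S=-i\partial_Y$. By
the second equation in \eqref{eq:system}, the spectral measure of $V_Z$
is the image under $\Gamma$ of a measure $\sigma_Z$. The first equation
reads $\partial_ZV_Z=(S-Z)V_Z$. If $\Pi$ is the spectral projection of
$S$ on a bounded set, we obtain
\begin{equation}\label{eq:evol}
\Pi V_Z=e^{ZS-Z^2/2}\,\Pi V_0\,.
\end{equation}
Thus $d\sigma_Z=e^{-(Z-s)^2}dm(s)$, where $dm=e^{s^2}d\sigma_0$. This
defines an $\mathcal I$-measurable random measure $m$, characterized by
\begin{equation}\label{eq:corr}
\Ex\big[U(X,Y,Z)\,\overline{U(0,0,Z)}\,\big|\,\mathcal I\big]
=\int e^{isY-is^2X/2}\,e^{-(Z-s)^2}\,dm(s)\,.
\end{equation}
Boosts normalize the group of translations and phases, so they preserve
$\mathcal I$. By \eqref{eq:corr}, the boost \eqref{eq:boost} shifts $m$
by $-Z_0$. Hence $m$ is stationary.

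Since $\int e^{-s^2}dm=\Ex[|V_0|^2\,|\,\mathcal I]$, the measure $m$
has finite second moments, and its intensity satisfies
$\Ex|U|^2=\sqrt\pi\,\rho$. We may assume that $\rho>0$. Apply
Lemma~\ref{lem:parabola} to $V_0$ under each ergodic law, and then
Proposition~\ref{prop:line}:
\begin{align*}
\Ex|U|^4&\geq\Ex\iint\big(2-\mathbf 1_{\{s=s'\}}\big)\,
e^{-s^2-s'^2}\,dm(s)\,dm(s')\\
&=\sqrt{\frac\pi2}\,\Big(2\int G\,d\gamma-\gamma(\{0\})\Big)
\geq\pi\beta\rho^2=\beta\big(\Ex|U|^2\big)^2\,.
\end{align*}

In the case of equality, $m=a\rho\sum_j\delta_{s_j}$ with $s_j=s_0+ja$.
Fix an ergodic law again, and let $c_j$ be $e^{s_j^2/2}$ times the
component of $V_0$ at the frequency $\Gamma(s_j)$. By \eqref{eq:evol},
\[
U(X,Y,Z)=\sum_jc_j\,e^{is_jY-is_j^2X/2}\,e^{-(Z-s_j)^2/2}\,.
\]
The variable $|c_j|$ is invariant under translations and phases, so it
is constant. Its square equals $m(\{s_j\})=a\rho$. When
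$\Ex|U|^2=1/\beta$, this is $a/(\beta\sqrt\pi)$, and $U\in\cM$.
\end{proof}

\section{Energy in large balls}

We begin with the upper bound.

\begin{prop}\label{prop:ub}
Under the assumptions of Theorem~\ref{thm:main},
\[
\inf_{u\in H^1_0(\Omega_L)}\cF(u,\nb_0)\leq
\Big(-\frac1{2\beta}+o(1)\Big)|\Omega_L|\,.
\]
\end{prop}

\begin{proof}
Let $r_*$ be a minimum point of $e(r)$. By Lemma~\ref{lem:band},
$r_*/q\to1$. Let $\varphi$ be the positive $2\pi$-periodic ground state
of $-\partial_z^2+2qr_*(1-\cos z)$, with $\varphi(0)=1$. By the
harmonic approximation and Agmon's estimate \cite{He},
$\varphi(Z/\sqrt q)$ converges locally uniformly to $e^{-Z^2/2}$, and
it is at most $Ce^{-|Z|}$ for $|Z|\leq\pi\sqrt q$.

Choose an odd integer $N=2\pi\sqrt q/a+O(1)$. For $\alpha\in[0,2\pi]$
and $y\in\R^2$, put
\[
w(x)=\sum_{j=1}^Ne^{ik_j\cdot(x'+y)}\varphi(x_3-\theta_j)\,,\qquad
\theta_j=\alpha+\frac{2\pi j}N\,,\qquad
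k_j=r_*(\cos\theta_j,\sin\theta_j)\,.
\]
By \eqref{eq:fiber}, $\cL w=\mu w$. As $N$ is odd, $k_i+k_j$ is never
zero, and so it determines the pair $\{i,j\}$. Take mean values over
$y$ and $\alpha$. At every point $x$, the means of $|w|^2$ and $|w|^4$
are
\begin{align*}
M_2&=\frac N{2\pi}\int_{-\pi}^\pi\varphi^2\,dz
\longrightarrow\frac{\sqrt\pi}a\,,\\
M_4&=\frac N{2\pi}\int_{-\pi}^\pi\Big(2\varphi(z)^2\sum_{j=1}^N
\varphi\big(z-\tfrac{2\pi j}N\big)^2-\varphi(z)^4\Big)dz
\longrightarrow\frac1a\sqrt{\frac\pi2}\Big(2\sum_{n\in\Z}G(na)-1\Big)\,.
\end{align*}
Hence $M_4/M_2^2\to\beta$.

Let $\eta\in C_c^\infty(\Omega_L)$ satisfy $0\leq\eta\leq1$ and
$|\nabla\eta|\leq Ct$, with $\eta=1$ at distance at least $1/t$ from
the boundary. Let $A^2=M_2/M_4$. Since $\cL w=\mu w$,
\[
\cF(A\eta w,\nb_0)=\int\Big(\frac{A^2}t|\nabla\eta|^2|w|^2
-A^2\eta^2|w|^2+\frac{A^4}2\eta^4|w|^4\Big)dx\,.
\]
The mean of this quantity over $y$ and $\alpha$ is
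$-|\Omega_L|M_2^2/(2M_4)+O(L^2/t)$. The infimum is no larger than the
mean, and $Lt\to\infty$.
\end{proof}

The next proposition contains the matching lower bound and the
description of the functions that attain it.

\begin{prop}\label{prop:ball}
Consider a sequence along which $q\to\infty$, $t\to0$ and
$\ell\to\infty$, and let $v\in H^1_0(B_\ell)$. Then
\[
\liminf\frac{\cF(v,\nb_0)}{|B_\ell|}\geq-\frac1{2\beta}\,.
\]
If $\cF(v,\nb_0)/|B_\ell|\to-1/(2\beta)$, then $\av{|v|^2}\to1/\beta$,
and for all $R,\delta>0$,
\[
\big|\{p\in B_\ell~:~d_R(v;p)>\delta\}\big|=o(|B_\ell|)\,.
\]
\end{prop}

\begin{proof}
It is enough to argue along subsequences. We may assume that
$\cF(v,\nb_0)\leq0$, so that Lemma~\ref{lem:apriori} applies, and that
$\av{|v|^2}$ and $\av{|v|^4}$ have limits $\rho_2$ and $\rho_4$.

\emph{Step 1: blow-up at a random point.} For $p\in\R^3$ put
\[
\Phi_p(X,Y,Z)=p+X\nb_0(p)+\frac Y{\sqrt q}\,\nu(p)
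+\frac Z{\sqrt q}\,e_3\,.
\]
Choose $p\in B_\ell$ and $\vartheta\in[0,2\pi]$ uniformly and
independently, and define
\[
U_q=e^{i\vartheta}e^{-ir_0X}\,v\circ\Phi_p\,.
\]
Up to the phase $e^{i\vartheta}$, this is $v_{p,Q}$ for the rotation
$Q$ with columns $\nb_0(p),\nu(p),e_3$.

For fixed $(X,Y,Z)$, the map $p\mapsto\Phi_p(X,Y,Z)$ is a
volume-preserving bijection of $\R^3$, and it moves points by a bounded
amount. So for every $h\geq0$,
\begin{equation}\label{eq:transfer}
\Ex\,h\big(\Phi_p(X,Y,Z)\big)\leq\av h\,.
\end{equation}
For $h=|v|^2$ the two sides differ by $O(\ell^{-1/2})$, locally
uniformly in $(X,Y,Z)$. This follows from $\av{|v|^4}\leq4$ and the
Cauchy-Schwarz inequality.

Write $z=Z/\sqrt q$. The operators $D_1$, $q^{-1/2}D_2$ and
$q^{-1/2}\partial_3$ act on $U_q$ as
\[
\cos z\,(\partial_X+ir_0)+\sqrt q\sin z\,\partial_Y-iq\,,\qquad
\cos z\,\partial_Y-\frac{\sin z}{\sqrt q}(\partial_X+ir_0)\,,\qquad
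\partial_Z\,.
\]
On bounded sets, their coefficients converge smoothly to those of
\[
\partial_X+Z\partial_Y-i\big(\tfrac14+\tfrac12Z^2\big)\,,\qquad
\partial_Y-iZ\,,\qquad\partial_Z\,.
\]
These three operators control the gradient. By \eqref{eq:ap1} and
\eqref{eq:transfer}, $\Ex\|U_q\|^2_{H^1((-R,R)^3)}$ is bounded for each
$R$. So the laws of $U_q$ are tight in $L^2_{\rm loc}(\R^3)$, and a
subsequence converges in law to some $U$.

\emph{Step 2: the limit is in $\mathcal S$.} By \eqref{eq:ap1},
$\av{|q^{-1/2}(\partial_3+iD_2)v|^2}\to0$. Testing against a compactly
supported smooth function and using \eqref{eq:transfer}, we see that
$U$ almost surely satisfies the first equation in \eqref{eq:system}.
In the variables $(X,Y,Z)$, the operator $(\Delta'+r_0^2)/(2r_0)$
becomes
\[
i\partial_X+\frac q{2r_0}\partial_Y^2+\frac1{2r_0}\partial_X^2\,.
\]
Thus \eqref{eq:ap2} gives the second equation in the same way.

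\emph{Step 3: the limit is stationary.} Invariance under constant
phases is built in. Replace $p$ by $p'=\Phi_p(X_0,Y_0,0)$ or by
$p'=\Phi_p(0,0,Z_0)$. In both cases the laws of $p$ and $p'$ differ by
$o(1)$ in total variation.

In the first case the frame does not change, and $U_q$ is translated by
$(X_0,Y_0)$ and multiplied by a constant phase. In the second case the
frame turns by the angle $\alpha=Z_0/\sqrt q$. Then $U_q$ is replaced
by $e^{ir_0(X'-X)}U_q(X',Y',Z+Z_0)$, where
\[
X'=X\cos\alpha-\frac{Y\sin\alpha}{\sqrt q}\,,\qquad
Y'=Y\cos\alpha+\sqrt q\,X\sin\alpha\,.
\]
Here $X'\to X$, $Y'\to Y+Z_0X$ and $r_0(X'-X)\to-Z_0Y-Z_0^2X/2$. So
these transformations converge to the boost \eqref{eq:boost}, uniformly
on compact subsets of $L^2_{\rm loc}$. Hence $U$ is stationary.

\emph{Step 4: conclusion.} By \eqref{eq:transfer} and lower
semicontinuity, $\Ex|U|^4\leq\rho_4$. The bound on the fourth moments
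makes the local $L^2$-masses of $U_q$ uniformly integrable, so
$\Ex|U|^2=\rho_2$. Using $\cL\geq\mu$ and Theorem~\ref{thm:limit}, we
obtain
\[
\liminf\frac{\cF(v,\nb_0)}{|B_\ell|}\geq-\rho_2+\frac12\Ex|U|^4
\geq-\rho_2+\frac\beta2\rho_2^2\geq-\frac1{2\beta}\,.
\]
If the left side equals $-1/(2\beta)$, then $\rho_2=1/\beta$ and
equality holds in Theorem~\ref{thm:limit}. So $U\in\cM$ almost surely,
and the distance from $U_q$ to $\cM$ in $L^2((-R,R)^3)$ tends to $0$ in
probability. Since $\cM$ is invariant under constant phases, this
distance is at least $d_R(v;p)$.
\end{proof}

After a rigid motion, Proposition~\ref{prop:ball} applies to any ball
and any helix. Since it holds along every sequence, its conclusions are
uniform with respect to the ball, the helix and $v$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=1/t$ and $K_0(q,t)=4t^2\kappa^{-2}\Lambda(q,t)$, where
$\Lambda$ is given by Lemma~\ref{lem:freeze}. Put
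$u=\kappa t^{-1/2}\psi$, and write
\[
\mathcal E(\psi,\nb)=t^2\kappa^{-2}\big(\cF(u,\nb)+\mathcal P\big)\,.
\]
The rescaled elastic energy $\mathcal P$ satisfies
$\mathcal P\geq4\Lambda\int_{\Omega_L}N(\nb)\,dx$. By
Proposition~\ref{prop:ub},
\begin{equation}\label{eq:ub}
\cF(u,\nb)+\mathcal P\leq\Big(-\frac1{2\beta}+o(1)\Big)|\Omega_L|\,.
\end{equation}

\emph{Step 1: localization.} Let $\chi\in C_c^\infty(B_\ell)$ satisfy
$0\leq\chi\leq1$ and $|\nabla\chi|\leq C\ell^{-3/4}$, with $\chi=1$ in
$B_{\ell-\ell^{3/4}}$. Put $\chi_y=\chi(\cdot-y)$ and
\[
\omega=\int\chi^2\,dx=|B_\ell|\big(1+o(1)\big)\,,\qquad
\varepsilon=\frac1{t\omega}\int|\nabla\chi|^2\,dx=O(t^{1/2})\,,\qquad
\tilde u=\sqrt{1-\varepsilon}\,u\,.
\]
We use the IMS localization formula, the inequality
$\chi^4\leq\chi^2$, and $|u|^2-\frac12|u|^4\leq\frac12$. They give
\begin{align}
\frac1{(1-\varepsilon)\omega}\int_{\R^3}\cF(\chi_y\tilde u,\nb)\,dy
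&\leq\cF(u,\nb)+\varepsilon\int_{\Omega_L}
\Big(|u|^2-\frac12|u|^4\Big)dx\notag\\
&\leq\cF(u,\nb)+\frac\varepsilon2|\Omega_L|\,,\label{eq:ims}
\end{align}
where $\cF$ is always integrated over $\Omega_L$.

Let $\Omega'=\{y:B_{2\ell}(y)\subset\Omega_L\}$. The points
$y\notin\Omega'$ for which $B_\ell(y)$ meets $\Omega_L$ fill a volume
$O(\ell L^2)$. For each of them,
$\cF(\chi_y\tilde u,\nb)\geq-Cq^2t^{-2}|B_\ell|$. Their contribution to
the left side of \eqref{eq:ims} is therefore at least
$-Cq^2t^{-3}L^2=o(|\Omega_L|)$. For $y\in\Omega'$ put
\[
g(y)=\frac{\cF(\chi_y\tilde u,\nb)}{|B_\ell|}
+\frac\Lambda{|B_{2\ell}|}\int_{B_{2\ell}(y)}N(\nb)\,dx\,.
\]
The integral of the second term over $\Omega'$ is at most
$\mathcal P/4$. With $c=|B_\ell|/((1-\varepsilon)\omega)=1+o(1)$, we
conclude that
\begin{equation}\label{eq:lb}
\cF(u,\nb)+\frac12\mathcal P\geq c\int_{\Omega'}g(y)\,dy-o(|\Omega_L|)\,.
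\end{equation}

\emph{Step 2: the energy.} If $g(y)\leq0$, Lemma~\ref{lem:freeze}
provides a helix $\mathbf h_y$ with
\begin{equation}\label{eq:helix}
|B_\ell|^{-1}\cF(\chi_y\tilde u,\mathbf h_y)\leq g(y)+t\,.
\end{equation}
By Proposition~\ref{prop:ball}, it follows that
$g\geq-1/(2\beta)-o(1)$ uniformly on $\Omega'$. Comparing
\eqref{eq:lb} with \eqref{eq:ub}, we obtain
\[
\mathcal P=o(|\Omega_L|)\,,\qquad
\cF(u,\nb)=\Big(-\frac1{2\beta}+o(1)\Big)|\Omega_L|\,,\qquad
\int_{\Omega'}\Big|g+\frac1{2\beta}\Big|\,dy=o(|\Omega_L|)\,.
\]
This proves assertion (1). It also yields a set
$\Omega''\subset\Omega'$ of measure $(1-o(1))|\Omega_L|$ on which
$g\to-1/(2\beta)$ uniformly. By \eqref{eq:helix}, the second part of
Proposition~\ref{prop:ball} applies to $\chi_y\tilde u$, uniformly in
$y\in\Omega''$.

\emph{Step 3: the density.} The function $s\mapsto\cF(su,\nb)$ is
minimal at $s=1$. Hence
$\int|u|^4\,dx=-2\cF(u,\nb)=O(|\Omega_L|)$. Let
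$\varrho(y)=\omega^{-1}\int\chi_y^2|u|^2\,dx$. By Step 2,
$\varrho\to1/\beta$ uniformly on $\Omega''$. By Jensen's inequality,
$\int\varrho^2\,dy\leq\int|u|^4\,dx$. The Cauchy-Schwarz inequality on
$LD\setminus\Omega''$ now gives
\[
\int_{LD}\varrho\,dy=\big(\beta^{-1}+o(1)\big)|LD|\,.
\]
This integral differs from $\int_{LD}|u|^2\,dx$ by at most the integral
of $|u|^2$ over the $\ell$-neighborhood of $\partial(LD)$. By the
Cauchy-Schwarz inequality again, the difference is $o(L^3)$. This
proves assertion (2).

\emph{Step 4: the structure.} Let
$\Sigma=\{p\in\Omega_L:d_R(\tilde u;p)>\delta/2\}$. If
$|p-y|<\ell-\ell^{3/4}-2R$, then
$d_R(\tilde u;p)=d_R(\chi_y\tilde u;p)$. By Step 2, we therefore have
$|\Sigma\cap B_\ell(y)|=o(|B_\ell|)$, uniformly in $y\in\Omega''$. The
remaining points $y$ for which $B_\ell(y)$ meets $\Omega_L$ fill a
volume $o(|\Omega_L|)$. Thus
\[
|\Sigma|=\frac1{|B_\ell|}\int_{\R^3}|\Sigma\cap B_\ell(y)|\,dy
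=o(|\Omega_L|)\,.
\]
Finally, $\cM$ is bounded in $L^2((-R,R)^3)$ and $\varepsilon\to0$. So
$d_R(u;p)\leq\delta$ for all $p\in\Omega_L\setminus\Sigma$ when $q$ is
large. This proves assertion (3).
\end{proof}

\end{document}
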